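\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\Hh}{\mathcal H}

\title{Quantization of symplectic groupoids to all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cattaneo, Dherin and Felder proved that the tree part of Kontsevich's formula generates a formal symplectic groupoid over $\R^d$. We extend this to all loop orders, to non-formal momenta and to all Poisson manifolds. Up to equivalence, every star product is the expansion of a Fourier integral operator attached to the local symplectic groupoid and associative modulo $O(\hbar^\infty)$ on a fixed neighborhood of the units. The operator is unique up to a unique gauge transformation. For analytic Poisson structures on $\R^d$, all loop orders converge on one domain, with factorial bounds. The restriction to a neighborhood of the units cannot be removed in general. It can be removed if there is a Hausdorff symplectic groupoid with $2$-connected fibres.
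\end{abstract}

\maketitle

\section{Introduction}

We quantize the local symplectic groupoid of an arbitrary Poisson manifold to all orders in $\hbar$, and we classify the quantizations. This section reviews what is known, formulates the problem and states the results.

\subsection{Quantization by symplectic groupoids}

The program of Karasev, Weinstein and Zakrzewski \cite{Ka,We,Za} has two steps. One integrates a Poisson manifold to a symplectic groupoid, and then turns the graph of the multiplication into an associative bilinear operator. Plane waves reveal the link with deformation quantization. For a Poisson structure $\alpha$ on $\R^d$, Kontsevich's product \cite{Ko} satisfies \cite[\S7]{CDF}
\begin{gather}
e^{p_1x/h}*e^{p_2x/h}=\exp\sum_{j\ge0}h^{j-1}\hat D^j(p_1,p_2,x),\label{exp}\\
\hat D^j=\delta_{j0}\,x(p_1+p_2)+\sum_{n\ge1}\frac1{n!}\sum_{\Gamma\in C^j_n}W_\Gamma\hat B_\Gamma(p_1,p_2,x).\label{loops}
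\end{gather}
Here $C_n^j$ consists of the Kontsevich graphs of type $(n,2)$ whose aerial part is connected and has $j$ loops, $W_\Gamma$ is the weight, and $\hat B_\Gamma$ is the symbol of the associated bidifferential operator. Each $\hat D^j$ is a formal series in $p=(p_1,p_2)$.

The main theorem of Cattaneo, Dherin and Felder \cite{CDF} says that $\hat D^0$ is the unique natural formal solution, with first order term $\alpha$, of the symplectic groupoid associativity (SGA) equation. Karabegov \cite{Kb} attached a formal symplectic groupoid to every natural star product on a manifold. Dherin \cite{Dh} proved that $\hat D^0$ converges when $\alpha$ is analytic. Cabrera \cite{Ca} proved that, for smooth $\alpha$, it is the Taylor series of a smooth generating function of a local symplectic groupoid.

Cattaneo, Dherin and Weinstein \cite{CDW4} set up an operator calculus for the second step and proposed that associative amplitudes should yield star products. Recently Cabrera and Ledesma \cite{CL} settled the leading order of the amplitude. They constructed and classified associative half-densities, and showed that the one-loop factor of \eqref{exp} is equivalent to a canonical one. To our knowledge the higher orders were open.

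\begin{center}
\begin{tabular}{|l|c|c|}
\hline
 & formal in $p$ & smooth in $p$\\ \hline
phase ($j=0$) & \cite{CDF,Kb} & \cite{Ca}\\
leading amplitude ($j=1$) & \cite{Ko} & \cite{CL}\\
all orders & \cite{Ko} & this paper\\ \hline
\end{tabular}
\end{center}

\subsection{The quantum integration problem}

Let $(M,\alpha)$ be a smooth Poisson manifold of dimension $d$. Functions are complex valued, $\hbar\in(0,1]$ and $h=\hbar/i$. A \emph{star product} is an associative series $\star=\sum h^kC_k$ of bidifferential operators with $C_0(f,g)=fg$ and $C_1(f,g)-C_1(g,f)=2\alpha(df,dg)$. An \emph{equivalence} is a series $T=1+hT_1+\cdots$ of differential operators. It acts by $T\cdot\star=T\circ\star\circ(T^{-1}\otimes T^{-1})$.

There is a local symplectic groupoid $G$ integrating $\alpha$, unique up to isomorphism near the units \cite{CDW,Ka}. We realize it on a neighborhood of the zero section $M\subset T^*M$, with the canonical symplectic form and with $M$ as units. In a chart, the graph $\Lambda_n$ of the $n$-fold product has a generating function $S_n(p_1,\dots,p_n,x)$ near the units:
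\[
g_j=(p_j,\nabla_{p_j}S_n),\qquad g_1\cdots g_n=(\nabla_xS_n,x),\qquad S_n(0,x)=0 .
\]
The function $S=S_2$ equals $x(p_1+p_2)+\beta_x(p_1,p_2)+O(p^3)$, where $\beta$ is bilinear with antisymmetric part $\alpha$.

For a neighborhood $\Omega$ of $M$ in $G$, let $\Omega_n$ be the set of composable strings $(g_1,\dots,g_n)$ with all products $g_i\cdots g_j$, $i\le j$, in $\Omega$. Put $\Omega_0=M$, and view $\Omega_n$ as an open part of $\Lambda_n$. Let $\F_n$ be the space of $n$-linear semiclassical Fourier integral operators attached to $\Lambda_n$, taken microlocally on $\Omega_n$ modulo $O(\hbar^\infty)$ (see Section~\ref{calc}). Near the units they read
\begin{equation}\label{fio}
B(u_1,\dots,u_n)(x)=\frac1{(2\pi\hbar)^{nd}}\int e^{S_n(p,x)/h}\,b(p,x;h)\prod_j\tilde u_j(p_j)\,dp,
\end{equation}
where $\tilde u(p)=\int e^{-py/h}u(y)\,dy$ and $b\sim b_0+hb_1+\cdots$ has smooth coefficients. We call $B$ \emph{normalized} if its principal symbol vanishes nowhere and $b_0(0,x)=1$. We write $B\circ_jC$ for the substitution of $C$ in the $j$th argument of $B$.

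\begin{Definition}
A \emph{quantization} of $G$ on $\Omega$ is a normalized $m\in\F_2$ with $m\circ_1m=m\circ_2m$ in $\F_3$. A \emph{gauge transformation} is a normalized pseudodifferential operator $P\in\F_1$, acting by $P\cdot m=P\circ m\circ(P^{-1}\otimes P^{-1})$.
\end{Definition}

In a chart, associativity of $m$ is the \textbf{quantum SGA equation} for $K=e^{S/h}b$:
\begin{multline}\label{qsga}
\int K(p_1,p_2,y)K(q,p_3,x)e^{-qy/h}\,dy\,dq\\
\sim\int K(p_2,p_3,y)K(p_1,q,x)e^{-qy/h}\,dy\,dq .
\end{multline}
Both sides are expanded by stationary phase, at the critical point near $(y,q)=(x,0)$, for fixed small $p_1,p_2,p_3$. Equality of the phases is the SGA equation of \cite{CDF}.

On functions independent of $\hbar$, an operator $B\in\F_n$ has an asymptotic expansion $E(B)$, which is a series of $n$-differential operators. It only sees the Taylor series $\hat S_n$ and $\hat b$ at $p=0$. A series $\mu$ of $n$-differential operators is \emph{adapted} to $G$ if, in the charts of an atlas,
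\begin{equation}\label{adapted}
\mu(e^{\xi_1x},\dots,e^{\xi_nx})=e^{\hat S_n(h\xi,x)/h}\,\hat b(h\xi,x;h)
\end{equation}
for some formal series $\hat b$ in $(p,h)$ with coefficients smooth in $x$.

\medskip\noindent\textbf{Quantum integration problem.} \emph{Does $G$ admit a quantization? Which star products arise as expansions, and do they determine the quantization?}\medskip

Borel's lemma alone does not answer this, since it solves \eqref{qsga} only up to errors flat at $p=0$. These errors must be removed at all orders on one neighborhood.

\subsection{Main results}

\begin{Theorem}\label{main}
Let $(M,\alpha)$ be any Poisson manifold and $G$ as above. There are arbitrarily small neighborhoods $\Omega$ of $M$, depending only on $G$, with the following properties.
\begin{enumerate}
\item Every star product is equivalent to the expansion of a quantization of $G$ on $\Omega$. It is equal to such an expansion if and only if it is adapted to $G$.
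\item Every equivalence from $E(m)$ to $E(m')$, where $m,m'$ are quantizations on $\Omega$, is the expansion of exactly one gauge transformation taking $m$ to $m'$.
\end{enumerate}
\end{Theorem}

By Kontsevich's existence and classification theorem \cite{Ko}, quantizations therefore exist. Their gauge classes correspond bijectively to the equivalence classes of formal Poisson structures $h\alpha+h^2\alpha_2+\cdots$.

In coordinates we obtain the all-order form of the theorems of \cite{CDF,Dh,Ca}.

\begin{Theorem}\label{coord}
Let $M$ be open in $\R^d$.
\begin{enumerate}
\item There are smooth functions $D^0,D^1,\dots$, all defined on one neighborhood of $\{p=0\}$ and with Taylor series \eqref{loops}, such that $K=\exp\sum h^{j-1}D^j$ solves \eqref{qsga} on one neighborhood of $\{p=0\}$. Given $D^0$, the solution is unique there up to a unique gauge transformation with expansion $1$.
\item Suppose that $\alpha$ extends holomorphically to the polydisc of radius $2R$ about $x_0$, with $|\alpha^{kl}|\le A$. Put $\rho=R/(1152\,d^2A)$. Then all the series \eqref{loops} converge absolutely for $|x-x_0|_\infty<R$ and $|p|_\infty<\rho$, and
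\[
|\hat D^j|\le4\,j!\,(R\rho)^{1-j}\qquad(j\ge1).
\]
Their sums solve \eqref{qsga} near $(p,x)=(0,x_0)$.
\end{enumerate}
\end{Theorem}

One would like to drop the restriction to small momenta. For $V\subset T^*M$ open, let $\Hh(V)$ be the space of tempered families $u_\hbar$ microlocalized in a compact subset of $V$, modulo $O(\hbar^\infty)$. Call a quantization $m$ \emph{globalizable} if there are a neighborhood $V\subset\Omega$ of $M$, an associative algebra $\mathcal A$ and a linear injection $\iota:\Hh(V)\to\mathcal A$ such that
\[
\iota(u)\iota(v)=\iota(m(u,v))
\]
whenever all composable pairs in $WF(u)\times WF(v)$ lie in $V_2$. This holds, for instance, if $m$ agrees near the zero section with an associative product on all tempered families modulo $O(\hbar^\infty)$.

\begin{Theorem}\label{global}
Let $m$ be a quantization of $G$.
\begin{enumerate}
\item If $m$ is globalizable, then $(M,\alpha)$ is integrable. Moreover, in any symplectic groupoid over it, the symplectic form has integral zero on every $2$-sphere in a target fibre.
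\item If $(M,\alpha)$ has a Hausdorff symplectic groupoid $\G$ with $2$-connected target fibres, then $m$ is globalizable. One can take for $\mathcal A$ the compactly supported microfunctions on $\G$, with a product attached to the whole graph of the multiplication.
\end{enumerate}
\end{Theorem}

The obstruction by integrability is not our discovery. Cabrera and Fernandes announced it for star products given by Fourier integral operators, and pointed out that partial algebras may be needed \cite{CFe}. We include a proof in our setting, based on the theorem of Fernandes and Michiels \cite{FM}. Theorem~\ref{main} shows that the partial products always exist.

Section~\ref{calc} describes the calculus and Section~\ref{ex} gives examples. Sections~\ref{flat} to \ref{proof} prove Theorem~\ref{main}. The last two sections prove Theorems~\ref{coord} and \ref{global}.

\subsection{What remains open}

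All operator identities here hold modulo $O(\hbar^\infty)$; we do not construct exactly associative products at fixed $\hbar$. We also do not decide globalizability in the cases that lie between the two parts of Theorem~\ref{global}.

\section{Recovering the star product from the operator}\label{calc}

\subsection{Good neighborhoods}

We write $s,t$ for source and target, so $gg'$ requires $s(g)=t(g')$. A tangent vector to $\Lambda_n$ at a unit that is killed by all the $dp_j$ is tangent to $M$. Hence $(p_1,\dots,p_n,x)$ are coordinates on $\Lambda_n$ near $M$, which is why $S_n$ exists. The unit axioms give $S_n=x\sum p_j+O(p^2)$.

A function or section on $\Omega_n$ is \emph{flat} if it vanishes to infinite order along $M$, the strings of units. Let $C^n$ be the space of flat functions on $\Omega_n$, so that $C^0=0$. The groupoid differential
\begin{multline*}
\delta c(g_1,\dots,g_{n+1})=c(g_2,\dots,g_{n+1})+\sum_{j=1}^n(-1)^jc(\dots,g_jg_{j+1},\dots)\\
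+(-1)^{n+1}c(g_1,\dots,g_n)
\end{multline*}
makes $C^\bullet$ a complex. We always take $\Omega$ so small that the product is defined, with Lagrangian graph, on its composable pairs, and is associative on its composable triples.

\begin{Definition}
The neighborhood $\Omega$ is \emph{good} if
\begin{enumerate}
\item[(A)] each pair $(\Omega_n,M)$ is $2$-connected;
\item[(B)] $H^n(C^\bullet,\delta)=0$ for $n=1,2,3$.
\end{enumerate}
\end{Definition}

Good neighborhoods are constructed in Section~\ref{flat}. Assume for now that $\Omega$ is good. By (A), $H^q(\Omega_n,M)=0$ for $q\le2$ with any coefficients. Thus a nowhere vanishing function equal to $1$ on $M$ has a unique logarithm vanishing on $M$, and a trivialization of a line bundle over $M$ extends to $\Omega_n$.

Let $\theta=p\,dx$. By (A) again, the closed form $\mathrm{mult}^*\theta-\sum\mathrm{pr}_j^*\theta$ on $\Omega_n$ has a unique primitive $\psi_n$ vanishing on $M$. In a chart, $\psi_n=S_n-\sum p_j\nabla_{p_j}S_n$. By uniqueness the $\psi_n$ add under substitution of products. In particular $\delta\psi_2=0$.

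\subsection{The calculus}

We use the standard theory of semiclassical Fourier integral operators \cite[Ch.~8]{GS}; see \cite{CDW4} for operators of the form \eqref{fio}. Operators attached to $\Lambda_n$, with amplitudes expanding in integer powers of $h$, form a sheaf on $\Lambda_n$ once microlocally negligible operators are factored out. The space $\F_n$ consists of its sections over $\Omega_n$. The additive constant in the phase is fixed by requiring the critical value to be $\psi_n$, and the order is fixed by \eqref{fio}. We need two facts.

\begin{enumerate}
\item[(F1)] $\F_n$ is a complete torsion-free $\C[[h]]$-module. The principal symbol $\sigma$ identifies $\F_n/h\F_n$ with the sections of a line bundle $L_n$ on $\Omega_n$. In \eqref{fio}, $\sigma(B)$ is represented by $b_0$.
\item[(F2)] If $B\in\F_n$ and $C\in\F_k$, then $B\circ_jC\in\F_{n+k-1}$. These operations obey the usual rules for substitution of multilinear maps. Under a fixed isomorphism of line bundles, $\sigma(B\circ_jC)$ is the product
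\[
\sigma(B)(g_1,\dots,g_j\cdots g_{j+k-1},\dots,g_{n+k-1})\;\sigma(C)(g_j,\dots,g_{j+k-1}).
\]
\end{enumerate}

Fact (F2) is the transverse composition theorem. It applies because the intermediate arrow $g_j\cdots g_{j+k-1}$ is a smooth function of the inputs, and because the phases add as they should.

An element of $\F_n$ acts on $u_1,\dots,u_n\in\Hh(\Omega)$ if all composable strings in $\prod WF(u_j)$ lie in $\Omega_n$. So a quantization satisfies $m(m(u,v),w)=m(u,m(v,w))$ for all $u,v,w\in\Hh(V)$, for a fixed neighborhood $V$ of $M$. This covers $C_c^\infty(M)$ and also functions oscillating with frequency of order $1/\hbar$.

\subsection{The expansion}

Suppose the $u_j$ do not depend on $\hbar$. Only the germ of $B$ along $M$ then contributes. Substitute $p=\hbar\eta$ in \eqref{fio} and apply Taylor's formula in $\hbar$. The remainders grow polynomially in $\eta$, while the Fourier transforms of the localized $u_j$ decay rapidly. This gives the expansion $E(B)$ and shows that it satisfies \eqref{adapted}.

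The map $E$ commutes with substitution. The $h^0$ term of $E(B)$ is $b_0(0,x)u_1\cdots u_n$, which trivializes $L_n$ over $M$. We call $B$ \emph{flat} if $E(B)=0$; equivalently, all the $b_k$ are flat. Let $\E_n$ be the space of adapted series. The order of a multidifferential operator means its total order.

\begin{Lemma}\label{lift}
\begin{enumerate}
\item $\E_n=E(\F_n)$, and $\E_n$ is closed under $h$-adic limits.
\item An $n$-differential operator $c$ has order $\le k$ if and only if some element of $\E_n$ equals $h^kc+O(h^{k+1})$.
\item If $h^kB$ is flat, then $\sigma(B)$ is flat. Every flat section of $L_n$ is the symbol of a flat operator.
\item An element of $\E_n$ with $h^0$ term $u_1\cdots u_n$ is the expansion of a normalized operator.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\mu\in\E_n$, and let $\chi_\nu(x)$ be a partition of unity subordinate to the atlas. By Borel's lemma, $\chi_\nu\mu$ is the expansion of an operator \eqref{fio} with amplitude supported close to $p=0$. Summing gives $\mu\in E(\F_n)$.

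The first factor in \eqref{adapted} is $e^{x\sum\xi_j}(1+O(h))$, so it is invertible. The second is an arbitrary series $\sum h^kb^{(k)}(\xi,x)$ with $b^{(k)}$ polynomial in $\xi$ of degree $\le k$. This proves closedness and, with a partition of unity, (2).

The first claim in (3) is immediate. For the second, use a partition of unity on $\Omega_n$, and take $b=b_0$ in \eqref{fio} for the pieces that meet $M$.

For (4), take any lift $B$. By (A), $L_n$ has a nowhere vanishing section $e$ equal to $1$ on $M$. Write $\sigma(B)=\phi e$. Let $\chi$ be a cutoff equal to $1$ near $M$ and supported in $\{|\phi-1|<1\}$. Add to $B$ a flat operator with symbol $(\exp(\chi\log\phi)-\phi)e$.
\end{proof}

If $m$ is a quantization, then $E(m)$ is associative, so its first order term is a Hochschild cocycle. The antisymmetric part of such a cocycle is a bivector. By \eqref{adapted} this bivector is the antisymmetric part of $\beta$, which is $\alpha$. Hence $E(m)$ is a star product.

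\section{Basic examples}\label{ex}

\subsubsection*{Constant and linear structures}
For constant $\alpha$, the choice $S=x(p_1+p_2)+\alpha(p_1,p_2)$, $b=1$ gives the Moyal product. On the dual of a Lie algebra, $S=\langle CBH(p_1,p_2),x\rangle$ and $b=1$ give convolution in exponential coordinates. Simply connected Lie groups are $2$-connected, so here every quantization is globalizable.

\subsubsection*{Symplectic manifolds}
The target fibres of the fundamental groupoid are universal covers. Hence every quantization is globalizable if $\pi_2(M)=0$. None is globalizable if some sphere has nonzero area, for example when $M=S^2$.

\subsubsection*{A non-integrable structure}
On $\R^3$ take $\alpha^{kl}=(1+|x|^2)\epsilon^{klr}x_r$. The symplectic area of the sphere of radius $r$ is proportional to $r/(1+r^2)$. This has an isolated critical point, so $\alpha$ is not integrable \cite{CrF}. Theorem~\ref{main} and both parts of Theorem~\ref{coord} apply, but no quantization is globalizable.

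\section{Cohomology of flat cochains}\label{flat}

The aim of this section is the following statement.

\begin{Proposition}\label{good}
There are arbitrarily small good neighborhoods.
\end{Proposition}

We use van Est's double complex, as in \cite{Cr,LM}. Restricting to flat forms kills the Lie algebroid complex, and a convexity argument avoids any shrinking of the domain.

Write the points of $\Omega_{n+1}$ as $(g_1,\dots,g_n,y)$, and let $\pi:\Omega_{n+1}\to\Omega_n$ forget $y$. Its fibres are open in target fibres. We assume, as we may for small $\Omega$, that left translations are local diffeomorphisms between target fibres. Let $Z^{n,q}$ be the space of flat $q$-forms along the fibres of $\pi$, with the fibrewise differential $d$.

\begin{Lemma}\label{chase}
Suppose that the fibres of $\pi$ are connected and that each complex $(Z^{n,\bullet},d)$ is exact in degrees $1$ and $2$. Then {\rm(B)} holds.
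\end{Lemma}

\begin{proof}
Let $\partial_0,\dots,\partial_n:\Omega_{n+1}\to\Omega_n$ be all the face maps other than $\pi$. Each acts on $y$ by the identity or by a left translation. So $\delta=\sum(-1)^i\partial_i^*:Z^{n-1,q}\to Z^{n,q}$ commutes with $d$. It also satisfies $\delta\pi^*=\pi^*\delta$ on $C^\bullet$.

Let $A=\ker dt|_M$. By left translation, regard $\eta\in Z^{n,q}$ as a function with values in $\wedge^qA^*_{s(y)}$. For $n\ge1$ put
\[
(\kappa\eta)(g_1,\dots,g_{n-1},y)=(-1)^n\eta(g_1,\dots,g_{n-1},y,1_{s(y)}).
\]
This preserves flatness. Cancellation of terms gives $\kappa\delta+\delta\kappa=1$ for $n\ge1$. For $n=0$ we get $(\kappa\delta\eta)(y)=\eta(y)-\eta(1_{s(y)})=\eta(y)$, by flatness. Thus every row $0\to Z^{0,q}\to Z^{1,q}\to\cdots$ is exact.

Let $c\in C^3$ be a cocycle. Using the rows, choose $\eta_q\in Z^{2-q,q}$ with
\[
\pi^*c=\delta\eta_0,\qquad d\eta_0=\delta\eta_1,\qquad d\eta_1=\delta\eta_2 .
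\]
Then $\delta d\eta_2=0$, so $d\eta_2=0$. Using the hypotheses, we find successively flat $\zeta_1,\zeta_0,b$ with
\[
\eta_2=d\zeta_1,\qquad\eta_1-\delta\zeta_1=d\zeta_0,\qquad\eta_0-\delta\zeta_0=\pi^*b .
\]
Hence $c=\delta b$. In degrees $1$ and $2$ the same chase is shorter.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{good}]
Identify $G$ near $M$ with a neighborhood of the zero section of $A$, so that $t$ becomes the projection. Choose a Euclidean metric on $A$. For $a\in G$ near $M$, consider the function $y\mapsto|ay|^2$ near $0\in A_{s(a)}$. If $a$ is a unit, this is $|y|^2$. Its Hessian in $y$ is therefore positive definite for $(a,y)$ in a neighborhood $W$ of the pairs of units. Set
\[
\Omega=\{g:|g|<r(t(g))\}.
\]
By paracompactness we can take the smooth function $r>0$ so small that all composable pairs from $\Omega$ lie in $W$, and our other smallness assumptions hold.

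The fibre of $\pi$ over $(g_1,\dots,g_n)$ is cut out of the ball $|y|<r(s(g_n))$ by the inequalities
\[
|(g_i\cdots g_n)y|^2<r(t(g_i))^2,\qquad 1\le i\le n .
\]
The left sides are convex in $y$, and the right sides do not depend on $y$. So the fibre is convex and contains $0$.

Scaling the last arrow to $0$, then the previous one, and so on, deformation retracts $\Omega_n$ onto $M$. This gives (A). The maps $y\mapsto\tau y$, $0\le\tau\le1$, preserve $\Omega_{n+1}$ and fix $M$. Hence the radial homotopy operator of the Poincar\'e lemma is defined on all of $\Omega_{n+1}$ and preserves flatness. Lemma~\ref{chase} gives (B).
\end{proof}

\section{Star products adapted to the groupoid}\label{formal}

Let $d_H$ be the Hochschild differential. The principal symbol of an $n$-differential operator of order $N$ is a homogeneous polynomial of degree $N$ on $(T_x^*M)^n$. On symbols, $d_H$ acts as the differential of the additive group $T_x^*M$. We use the Hochschild--Kostant--Rosenberg computation in the following form. For $N\ge2$:
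\begin{itemize}
\item a homogeneous $1$-cocycle of degree $N$ is zero;
\item a homogeneous $2$-cocycle of degree $N$ is a coboundary if $N\ge3$, or if it is symmetric.
\end{itemize}
The homogeneous primitive is unique by the first point, so it is a smooth tensor field when the cocycle is.

\begin{Proposition}\label{normal}
Every star product is equivalent to an adapted one. Every equivalence between adapted star products belongs to $\E_1$.
\end{Proposition}

\begin{proof}
Suppose that $\mu-\star=h^kc+O(h^{k+1})$ with $\mu\in\E_2$ and $k\ge1$. For $k=1$ such a $\mu$ exists by Lemma~\ref{lift}(2). Since $\star$ is associative,
\[
\mu\circ_2\mu-\mu\circ_1\mu=h^kd_Hc+O(h^{k+1}).
\]
The left side lies in $\E_3$. By Lemma~\ref{lift}(2), $d_Hc$ has order $\le k$.

If $c$ has order $N>k$, its principal symbol is therefore a cocycle. When $N=2$ we have $k=1$, and the symbol is symmetric because $\beta$ and $C_1$ both have antisymmetric part $\alpha$. So in all cases we can lower the order of $c$ by subtracting a Hochschild coboundary. This changes neither $d_Hc$ nor the antisymmetric part of $c$. Iterating, we get $c=d_HQ+c'$ with $c'$ of order $\le k$.

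Replace $\star$ by $(1-h^kQ)\cdot\star=\star+h^kd_HQ+O(h^{k+1})$. Subtract from $\mu$ an element of $\E_2$ equal to $h^kc'+O(h^{k+1})$. Now $\mu\equiv\star$ modulo $h^{k+1}$. The process converges $h$-adically, and $\E_2$ is closed. This proves the first claim.

Next let $T\cdot\star=\star'$ with $\star,\star'$ adapted. Suppose that $TP^{-1}=1+h^kQ+O(h^{k+1})$ for an equivalence $P\in\E_1$; for $k=1$ take $P=1$. Then
\[
P\cdot\star-\star'=h^kd_HQ+O(h^{k+1})
\]
lies in $\E_2$, so $d_HQ$ has order $\le k$. If $Q$ had order $N>k$, its symbol would be a nonzero $1$-cocycle of degree $N\ge2$, which is impossible. Hence $(1+h^kQ)P\in\E_1$, and it agrees with $T$ modulo $h^{k+1}$. By induction and closedness, $T\in\E_1$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}

By Proposition~\ref{good}, it suffices to prove both assertions for an arbitrary good $\Omega$.

\begin{proof}
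\textbf{Existence.} Expansions are adapted, and every star product is equivalent to an adapted one. So let $\star$ be adapted. Lemma~\ref{lift}(4) gives a normalized $m$ with $E(m)=\star$. Its associator
\[
a(m)=m\circ_2m-m\circ_1m
\]
is flat. We remove it by adding flat operators to $m$.

\emph{Leading order.} Both terms of $a(m)$ are normalized. By (A) and Lemma~\ref{lift}(3), $\sigma(m\circ_2m)=e^c\sigma(m\circ_1m)$ with $c\in C^3$. Compare the symbols of the five products of four factors. By (F2), the two routes from $((u_1u_2)u_3)u_4$ to $u_1(u_2(u_3u_4))$ give
\[
e^{c(g_1,g_2,g_3)+c(g_1,g_2g_3,g_4)+c(g_2,g_3,g_4)}=e^{c(g_1g_2,g_3,g_4)+c(g_1,g_2,g_3g_4)} .
\]
Thus $e^{\delta c}=1$. Since $\delta c$ vanishes on $M$, it is zero. By (B), $c=\delta b$ with $b\in C^2$.

Add to $m$ a flat operator with symbol $(e^{-b}-1)\sigma(m)$. The new $m$ is normalized, and $c$ is replaced by $c-\delta b=0$. Hence $a(m)\in h\F_3$.

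\emph{Higher orders.} Suppose that $a(m)=h^kB$ with $k\ge1$. Write $\sigma(B)=c\,\sigma(m\circ_1m)$, so that $c\in C^3$. The associator of any bilinear map satisfies
\[
m\circ_2B-B\circ_1m+B\circ_2m-B\circ_3m+m\circ_1B=0 .
\]
All five fourfold products now have the same nowhere vanishing symbol. Taking symbols therefore gives $\delta c=0$. By (B), $c=\delta b$ with $b\in C^2$.

Let $Q$ be a flat operator with symbol $b\,\sigma(m)$. Replacing $m$ by $m-h^kQ$ replaces $c$ by $c-\delta b=0$. So the new associator lies in $h^{k+1}\F_3$.

Every step takes place on the same sets $\Omega_n$. By (F1) the corrections converge to a quantization with expansion $\star$.

\medskip\noindent
\textbf{Uniqueness.} Let $T\cdot E(m)=E(m')$. By Proposition~\ref{normal} and Lemma~\ref{lift}(4), $T=E(P_0)$ for a gauge transformation $P_0$. Replacing $m$ by $P_0\cdot m$, we may assume that $T=1$. Then $m'-m$ is flat.

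Write $\sigma(m')=e^c\sigma(m)$ with $c\in C^2$. Associativity of both products gives $\delta c=0$, so $c=\delta b$ with $b\in C^1$. Choose $P$ with $P-1$ flat and $\sigma(P)=e^{-b}$. By (F2), $\sigma(P\cdot m)=e^{\delta b}\sigma(m)=\sigma(m')$.

Suppose next that $m'-m=h^kB$ with $k\ge1$, and write $\sigma(B)=c\,\sigma(m)$ with $c\in C^2$. The leading term of $a(m')-a(m)=0$ gives $\delta c=0$, so $c=\delta b$. If $Q\in\F_1$ is flat with symbol $b$, then $(1-h^kQ)\cdot m\equiv m'$ modulo $h^{k+1}$. The product of all these gauge transformations converges. It has expansion $1$ and takes $m$ to $m'$.

Finally, suppose that $P\cdot m=m$ and $E(P)=1$. Then $\log\sigma(P)$ is a cocycle in $C^1$. It vanishes because $H^1(C^\bullet)=0$ and $C^0=0$. If $P=1+h^kQ$ with $k\ge1$, then $\sigma(Q)$ is likewise a cocycle in $C^1$, and vanishes. By induction $P=1$.
\end{proof}

\section{Comparison with Kontsevich's formula}

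\begin{proof}[Proof of Theorem~\ref{coord}]
(1) By Cabrera's theorem \cite{Ca}, there is a local symplectic groupoid whose generating function $D^0=S_\alpha$ has Taylor series $\hat D^0$. (He expands $S_{\tau\alpha}(p,x)=\tau^{-1}S_\alpha(\tau p,x)$ in $\tau$, which amounts to the same.)

A graph in $C_n^j$ has $n-1+j$ aerial edges and $n+1-j$ ground edges. Hence each $\hat D^j$ is a formal series in $p$, and $\hat D^1$ has no constant term. By \eqref{exp}, Kontsevich's product is adapted to this groupoid.

Apply Theorem~\ref{main} with $\Omega$ so small that \eqref{fio} is valid on all of $\Omega_n$ for $n\le3$. We obtain an amplitude $b$ with $\hat b=\exp\sum_{j\ge1}h^{j-1}\hat D^j$. Define the $D^j$ by $\log b=\sum_{j\ge1}h^{j-1}D^j$, using (A). Uniqueness is Theorem~\ref{main}(2).

(2) We first recall the bound $|W_\Gamma|\le4^n$ of Andler, Dvorsky and Sahi \cite{ADS}, which Dherin used for trees. The weight is $(2\pi)^{-2n}$ times the integral of the pullback of the volume form of the torus $(\R/2\pi\mathbb Z)^{2n}$. The map to the torus is given by the $2n$ angles $\arg\frac{z_l-z_k}{z_l-\bar z_k}$. Prescribing the value $\vartheta$ for one angle imposes the real quadratic equation
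\[
\operatorname{Im}\big(e^{-i\vartheta}(z_l-z_k)(\bar z_l-z_k)\big)=0 .
\]
Regular preimages of a point are nondegenerate solutions of $2n$ such equations. By B\'ezout's theorem there are at most $4^n$ of them, and the area formula gives the bound.

Put $a=n-1+j\le2n$. Let $k_v$ be the number of edges ending at the aerial vertex $v$, so $\sum k_v=a$. Cauchy's inequalities give
\[
|\hat B_\Gamma|\le d^{2n}A^nR^{-a}\rho^{\,n+1-j}\prod_vk_v!\,.
\]
There are at most $9^n$ ways to decide, for each edge, whether it is aerial and, if not, at which ground vertex it ends. The sum of $\prod k_v!$ over all choices of targets for the $a$ aerial edges is
\[
a!\binom{a+n-1}{n-1}\le8^na!\,.
\]
Also $a!/n!\le(n+j)!/n!\le2^{n+j}j!$. The graphs with $n$ aerial vertices thus contribute to $\hat D^j$ at most
\[
j!\,2^j(R\rho)^{1-j}\big(576\,d^2A\rho/R\big)^n=j!\,2^{j-n}(R\rho)^{1-j}.
\]
Only $n\ge j-1$ occurs. Summing over $n$ gives convergence and the stated bound.

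For these sums, the critical values and the stationary phase coefficients in \eqref{qsga} are analytic on one connected neighborhood of $(0,x_0)$. Their Taylor series at $p=0$ depend only on the $\hat D^j$. By (1) these Taylor series agree on the two sides, so the functions agree.
\end{proof}

\section{Away from the units}

\subsection{The obstructions}

\begin{proof}[Proof of Theorem~\ref{global}(1)]
Take a composable string $g_1,\dots,g_n$ in $V$, and two bracketings all of whose partial products lie in $V$. Let $g$ and $g'$ be the results.

Through each $g_j$ choose a small Lagrangian submanifold transverse to the source and target fibres, that is, a local Lagrangian bisection. Choose a Lagrangian state $u_j$ on it, microlocalized near $g_j$, with nonzero principal symbol at $g_j$. The composition of $\Lambda_2$ with two bisections is transverse. So $m$ sends two such states to a state on the product bisection. The principal symbols multiply, and the phase is the sum of the two phases and $\psi_2$.

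The two bracketings thus produce states $w,w'$ on bisections through $g,g'$, with nonzero principal symbols at these points. Since $\mathcal A$ is associative and $\iota$ is injective, $w=w'$. Hence $g\in WF(w')$ lies on the bisection through $g'$. As $s(g)=s(g')$, we get $g=g'$.

So all bracketings in the local groupoid $V$ agree. By the Mal'cev theorem of Fernandes and Michiels \cite{FM}, this fails for every local Lie groupoid with non-integrable algebroid. Therefore $(M,\alpha)$ is integrable.

The phases of $w$ and $w'$ at $g$ differ by a real number $a$. Comparing principal symbols shows that $e^{ia/\hbar}$ has a limit as $\hbar\to0$, so $a=0$. This means:
\begin{equation}\label{sums}
\text{the sum of the values of $\psi_2$ is the same along both bracketings.}
\end{equation}

Now take a symplectic groupoid over $M$, with symplectic form $\omega$, and identify it with $G$ near the units. Let $\gamma$ be a smooth map from $S^2$ to a target fibre. For nearby points of $S^2$ put
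\[
g(z,z')=\gamma(z)^{-1}\gamma(z'),\qquad c(z,z',z'')=\psi_2\big(g(z,z'),g(z',z'')\big).
\]
Since $\delta\psi_2=0$, $c$ is an Alexander--Spanier cocycle. Up to a nonzero constant, its de Rham representative is its antisymmetrized mixed second derivative on the diagonal \cite[\S1]{CM}.

We have $\psi_2=-\beta(p_1,p_2)+O(p^3)$ and $t(p,x)=x+\beta(\cdot,p)+O(p^2)$. So on $\ker dt|_M\cong T^*M$, both the antisymmetrized derivative of $\psi_2$ and $dp\wedge dx$ equal $-2\alpha$. By left invariance, $c$ represents a nonzero multiple of $[\gamma^*\omega]$.

Iterated midpoint subdivisions of the octahedron are arbitrarily fine triangulations of $S^2$ without separating triangles. By Whitney's theorem \cite{Wh} they have Hamiltonian cycles. Such a cycle $z_0,\dots,z_n$ cuts $S^2$ into two triangulated polygons without interior vertices. These define two bracketings of $g(z_0,z_1)\cdots g(z_{n-1},z_n)$. The partial products correspond to edges, so they lie in $V$ if the triangulation is fine. The difference of the two sums in \eqref{sums} is the value of $c$ on the fundamental cycle. Hence $\int\gamma^*\omega=0$.
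\end{proof}

\subsection{Quantization of the whole groupoid}

\begin{proof}[Proof of Theorem~\ref{global}(2)]
Identify $\G$ with $G$ near $M$. We show that the proof of Theorem~\ref{main} applies with $\Omega=\G$.

\emph{Property} (A). The map $\G_n\to M$ given by $t(g_1)$ is a submersion whose fibres are products of target fibres. A submersion is a Serre microfibration, and a Serre microfibration with $2$-connected fibres is a $3$-connected map \cite[Prop.~2.6]{GRW}. Since $M$ is a section, the pair $(\G_n,M)$ is $2$-connected.

\emph{Property} (B). The fibres of $\pi$ are target fibres. For a submersion with $2$-connected fibres, the fibrewise de Rham cohomology vanishes in degrees $1$ and $2$ (\cite[Thm.~2]{Cr}; see also \cite{Me}). So a closed $\eta\in Z^{n,q}$, $q=1,2$, has a primitive $\zeta$, which need not be flat.

On a tube where $y$ lies in a small ball, the radial homotopy gives a flat primitive $\zeta_0$. On that tube, $\zeta-\zeta_0$ equals $\pi^*f$ if $q=1$, and $d\zeta_1$ if $q=2$. Subtract from $\zeta$ either $\pi^*f$ or $d(\chi\zeta_1)$, where $\chi$ is a cutoff in the tube equal to $1$ near $M$. The result is a primitive equal to $\zeta_0$ near $M$, hence flat. Lemma~\ref{chase} now gives (B).

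\emph{Microfunctions on $\G$.} We glue local models, following the idea of the wave packet sheaves of Karasev and Maslov \cite{KM}. Since $H^2(\G,M;\R)=0$, the form $\theta$ near $M$ extends to a primitive of the symplectic form on $\G$.

Triangulate $\G$ with $M$ as a full subcomplex, so finely that the open star $U_\nu$ of each vertex has a Darboux chart $\phi_\nu$ into $T^*\R^d$. For $\nu\in M$, arrange that $U_\nu$ lies in the region of $T^*M$ where $\theta$ is canonical, and that $\phi_\nu$ comes from a chart of $M$. Write $\theta-\phi_\nu^*(p\,dx)=df_\nu$, with $f_\nu=0$ for $\nu\in M$.

On each overlap, quantize $\phi_\mu\phi_\nu^{-1}$ by an elliptic Fourier integral operator $F_{\mu\nu}=F_{\nu\mu}^{-1}$ on half-densities, with phase $f_\nu-f_\mu$. Take as principal symbol the Liouville half-density times a constant section of the Maslov bundle. For $\mu,\nu\in M$, use the change of coordinates.

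Then $F_{\lambda\mu}F_{\mu\nu}F_{\nu\lambda}$ is a pseudodifferential operator with constant principal symbol. These constants define a class in $H^2(\G,M;\C^*)=0$. After rescaling the $F_{\mu\nu}$ with $\mu,\nu$ not both in $M$, we may assume that they all equal $1$.

Suppose inductively that the triple product has symbol $1+h^kc_{\lambda\mu\nu}+O(h^{k+1})$. Then $c$ is a \v Cech cocycle of smooth functions. It is the coboundary of $b_{\mu\nu}=\sum_\lambda\chi_\lambda c_{\lambda\mu\nu}$, where $\chi_\lambda$ is a fixed partition of unity subordinate to the stars. Multiplying $F_{\mu\nu}$ by an operator with symbol $1-h^kb_{\mu\nu}$, for $\mu<\nu$ in some ordering, gains one order. There is a neighborhood of $M$ on which $\chi_\lambda=0$ for all $\lambda\notin M$. On it, the $F_{\mu\nu}$ with $\mu,\nu\in M$ are never changed.

In the limit $F_{\lambda\mu}F_{\mu\nu}=F_{\lambda\nu}$. The local sheaves of microfunctions therefore glue to a sheaf on $\G$. Near $M$ it is the sheaf of $T^*M$, once a positive density on $M$ is chosen. Let $\Hh(\G)$ be its space of compactly supported sections.

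\emph{Conclusion.} In a product of charts, consider the operators attached to $\Lambda_n$ with phase $\psi_n-f_{\nu_0}+\sum_{j\ge1}f_{\nu_j}$, where $\nu_0$ is the output chart. The $F_{\mu\nu}$ glue them into spaces $\F_n$ over $\G_n$. These satisfy (F1) and (F2), act on $\Hh(\G)$, and are the previous spaces near $M$. Lemma~\ref{lift} and Section~\ref{proof} now apply without change.

They give a quantization $\tilde m$ on all of $\G$ with $E(\tilde m)=E(m)$. Thus $\mathcal A=(\Hh(\G),\tilde m)$ is an associative algebra. On a small good neighborhood $V$, Theorem~\ref{main}(2) gives $\tilde m=P\cdot m$. The map $\iota=P:\Hh(V)\to\Hh(V)\subset\Hh(\G)$ is the required injection.
\end{proof}

\end{document}
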